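\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\mathbf{e}}
\def\va{\mathbf a}
\def\vu{\mathbf u}
\def\vv{\mathbf v}
\def\vx{\mathbf x}
\def\vy{\mathbf y}
\def\vz{\mathbf z}
\def\vX{\mathbf X}
\def\bxi{\bm{\xi}}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cY{\mathcal Y}

\begin{document}

\title[Weyl sums on submanifolds]{The Vinogradov mean value theorem on submanifolds}
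\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every smooth $m$-dimensional manifold of coefficients, Weyl sums of any degree and with arbitrary complex weights have square root cancellation in $L^{m(m+1)}$, locally away from a closed nowhere dense set. We assume no curvature, no rationality and no bound on the codimension. In general the exponent cannot be increased and the exceptional set cannot be omitted. This extends Wooley's theorem on rational subspaces to all manifolds, and gives the exponent conjectured by Demeter and Langowski at the generic points of every hypersurface.

The result follows from a sharp form of the Vinogradov mean value theorem for general smooth phases. We also apply this to Diophantine inequalities, to the Hausdorff dimension of the set of large Weyl sums on an algebraic variety, and to the moment curve, where we obtain square root cancellation for moments of order up to $(3+o(1))d^{2/3}$.
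\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Put $\e(x)=\exp(2\pi i x)$. To a vector $\vx\in\R^d$ we attach the polynomial $P_\vx(T)=x_1T+\ldots+x_dT^d$ and, given complex weights $\va=(a_n)$, the {\it Weyl sum\/}
$$
S_{\va,d}(\vx;N)=\sum_{n=1}^N a_n\e(P_\vx(n)).
$$
Write $s(d)=d(d+1)/2$, and let $\|\va\|$ be the $\ell^2$-norm of the weights over the range of summation. The {\it Vinogradov mean value theorem\/}, proved by Wooley~\cite{Wool1,Wool2} and by Bourgain, Demeter and Guth~\cite{BDG}, states in its weighted form that
\begin{equation}\label{eq:MVT}
\int_{[0,1]^d}|S_{\va,d}(\vx;N)|^{2s(d)}\,d\vx\le N^{o(1)}\|\va\|^{2s(d)},
\end{equation}
see~\cite[Corollary~1.4]{Wool2}. Thus $d$ free coefficients give square root cancellation in all moments of order at most $d(d+1)$. We ask whether $m$ free parameters give it up to order $m(m+1)$, however the coefficients depend on these parameters.

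\subsection{Previous results and questions}
Chen and Shparlinski~\cite{ChSh} proposed to study mean values and large values of Weyl sums on subsets of the space of coefficients. They obtained square root cancellation in $L^2$ on spheres, on the moment curve and on segments, together with weaker bounds for higher moments. In~\cite[Section~6]{ChSh} they asked for stronger results on algebraic varieties. More is known for two classes of manifolds.

The first consists of {\it rational subspaces\/}. Wooley~\cite[Theorem~1.1]{Wool2} proved that if $\varphi_1,\ldots,\varphi_m\in\Z[T]$ have a non-zero Wronskian, then
\begin{equation}\label{eq:Wooley}
\int_{[0,1]^m}\left|\sum_{n=1}^Na_n\e\left(y_1\varphi_1(n)+\ldots+y_m\varphi_m(n)\right)\right|^{2s(m)}d\vy\le N^{o(1)}\|\va\|^{2s(m)}.
\end{equation}
His proof works with congruences. He remarks that variants of it would apply to suitably smooth real functions, but we do not know of a published version. Sums involving one real exponent are treated in~\cite{AZ,Bhar,Poul}. For particular rational subspaces one can go beyond~\eqref{eq:Wooley}; for instance~\cite{Wool3} settles the case of unweighted sums on the hyperplane $x_1=0$.

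The second consists of {\it hypersurfaces with non-vanishing Gaussian curvature\/}. Demeter and Langowski~\cite[Conjecture~1.1]{DL} conjectured that on these there is square root cancellation in $L^{d(d-1)}$, and proved this for $d=2,3$. Their approach goes through the Fourier decay of the surface measure and mean values over small cubes. For later work on such local mean values and on small cap decoupling see~\cite{BCS,FFGH,JO}. They observed that $d(d-1)$ is the exponent of~\eqref{eq:MVT} in degree $d-1$, and raised the question of whether an estimate on general smooth hypersurfaces can be derived from that case.

\subsection{Mean values on arbitrary manifolds}
We show that near a generic point of any smooth manifold, of any dimension $m$, the exponent $m(m+1)$ is admissible.

Decoupling alone does not give this. To separate $N$ terms it needs a ball of radius $N^m$ in the rescaled parameters, while the domain of integration may have a side as short as $N$. For integer polynomials the missing room is supplied by periodicity. A general manifold has no periodicity, and we create it one coefficient at a time.

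Suppose that the coefficients of $n,\ldots,n^{r-1}$ are already averaged over full periods. There is then just enough room to decouple the sum into pieces of length $N^{1-r/(m+1)}$. On such a piece, the average over the manifold forces the {\it integer\/}
$$
n_1^r+\ldots+n_s^r-n_{s+1}^r-\ldots-n_{2s}^r
$$
to be $N^{o(1)}$. So we may average over the coefficient of $n^r$ as well, at almost no cost. After $m$ rounds we arrive at~\eqref{eq:MVT} in degree $m$.

Both steps have antecedents. The first uses the iteration of Pramanik and Seeger~\cite{PS} in a variable coefficient setting, in the spirit of Beltran, Hickman and Sogge~\cite{BHS}, who noted that their method also applies to the moment curve. Taylor expansion on short intervals is used to produce equations of Vinogradov type in~\cite{AZ,Daem,Poul}, and together with decoupling by Bourgain~\cite{Bourg}. The new point is that the two steps can be alternated, the scale reached by the first being exactly the one required by the second.

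\subsection{Notation and conventions}
The expressions $U\ll V$, $V\gg U$ and $U=O(V)$ all mean $|U|\le cV$ with a constant $c$. Such constants may depend on the dimensions, on the manifold and the compact set under consideration, on the constants in the hypotheses, and on the parameters $\eps>0$ (arbitrarily small) and $B>0$ (arbitrarily large). They never depend on $N$ or $\va$. We write $N^{o(1)}$ for a quantity which is $O(N^\eps)$ for every $\eps>0$, and we assume throughout that $N$ is a large integer.

Smooth means $C^\infty$. Manifolds are embedded and have no boundary, and $\mu$ is the surface measure. We use $\beta$ for multi-indices and $\dim$ for the Hausdorff dimension.

\section{Main results}

\subsection{General manifolds}
Let $\cM\subseteq\R^d$ be a smooth manifold of dimension $m\ge1$. The polynomials $P_\vv$, where $\vv$ runs over the non-zero tangent vectors at a point $\vx\in\cM$, have exactly $m$ different degrees $k_1<\ldots<k_m$.

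\begin{definition}
We call $(k_1,\ldots,k_m)$ the {\it type\/} of $\vx$. The point $\vx$ is {\it regular\/} if the type is constant near $\vx$. The set of regular points is denoted by $\cM^*$.
\end{definition}

The type is determined by the ranks of the maps $\vx\mapsto(x_j,\ldots,x_d)$ on $\cM$. Since rank is lower semicontinuous, $\cM^*$ is open and dense. If $\cM$ is real analytic then $\cM^*$ has full measure.

\begin{theorem}\label{thm:main}
Let $\cM\subseteq\R^d$ be any smooth manifold of dimension $m$, where $1\le m\le d$. For every compact set $\cK\subseteq\cM^*$ and all complex weights $\va$ we have
$$
\int_\cK|S_{\va,d}(\vx;N)|^{m(m+1)}\,d\mu(\vx)\le N^{o(1)}\|\va\|^{m(m+1)}.
$$
\end{theorem}

On a real algebraic variety of dimension $m$, the bound therefore holds on every compact set which avoids a certain subvariety of smaller dimension. On a hypersurface we get the exponent $d(d-1)$ of~\cite{DL} at all regular points, in every degree and with no curvature assumption. On a sphere these are all the points off one equator. Often there is nothing to remove.

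\begin{example}
Every point of a graph over the top $m$ coefficients has type $(d-m+1,\ldots,d)$. Hence for an {\it arbitrary\/} smooth map $G:\R^m\to\R^{d-m}$ we have
$$
\int_{[0,1]^m}\left|S_{\va,d}\left((G(\vy),\vy);N\right)\right|^{m(m+1)}d\vy\le N^{o(1)}\|\va\|^{m(m+1)}.
$$
\end{example}

\begin{remark}\label{rem:sharp}
Near a regular point $\vx_0$ of type $(k_1,\ldots,k_m)$, take $a_n=\e(-P_{\vx_0}(n))$. By Lemma~\ref{lem:chart} below, $|S_{\va,d}(\vx;N)|\gg N$ on a set of measure $\gg N^{-k_1-\ldots-k_m}$. So square root cancellation fails for moments of order greater than $2(k_1+\ldots+k_m)$. The type $(1,\ldots,m)$ shows that the exponent in Theorem~\ref{thm:main} cannot be increased. For any given manifold it is optimal up to the factor $1+2(d-m)/(m+1)$.
\end{remark}

The restriction to regular points is also necessary.

\begin{example}\label{ex:irreg}
Let $d\ge3$ and define a polynomial curve $\vx(y)$ by $\vx(0)=\mathbf 0$ and
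$$
\frac{\partial}{\partial y}P_{\vx(y)}(T)=\frac{1-(1-y^2T)^d}{dy^2}.
$$
Then $x_1(y)=y$, and only the origin is irregular. Put $y_0=N^{-1/2}$ and $\delta=cN^{-1/(2d+2)}$ with a small constant $c>0$. If $|y-y_0|\le\delta y_0$ and $(1-\delta)N\le n\le N$, then $1-y^2n\ll\delta$. Hence, as $y$ varies, $P_{\vx(y)}(n)-P_{\vx(y)}(N)$ changes by $O(y_0N\delta^{d+1})=O(c^{d+1})$. Take $a_n=\e(-P_{\vx(y_0)}(n))$ for these $n$ and $a_n=0$ otherwise. Then $\|\va\|^2\le N$, whereas
$$
\int_0^1|S_{\va,d}(\vx(y);N)|^2dy\gg\delta y_0(\delta N)^2\gg N^{3d/(2d+2)}\ge N^{9/8}.
$$
\end{example}

Following~\cite{ChSh}, we let $\cE_{\va,d,\alpha}$ be the set of $\vx\in\R^d$ such that $|S_{\va,d}(\vx;N)|\ge N^\alpha$ for infinitely many $N$. The next bound concerns the whole of a variety, including its singular and irregular points, and is non-trivial for every $\alpha>1/2$.

\begin{cor}\label{cor:HD}
Let $\cV\subseteq\R^d$ be a real algebraic or semialgebraic set of dimension $m$. If $|a_n|\le n^{o(1)}$ and $1/2<\alpha<1$, then
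$$
\dim(\cE_{\va,d,\alpha}\cap\cV)\le m-\frac{m(m+1)}{2d}(2\alpha-1).
$$
\end{cor}

\subsection{General phases}
Theorem~\ref{thm:main} is a special case of a result in which the phase has no algebraic structure at all. Let $\cU\subseteq\R^m$ be an open ball and let $\Phi:\cU\times[1,2]\to\R$ be smooth. Suppose that
$$
\frac{\partial\Phi}{\partial y_i}(\vy,t)=L_i\,g_i(\vy,t),\qquad 1\le L_1\le\ldots\le L_m\le N^C,
$$
where on $\cU\times[1,2]$ we have
\begin{equation}\label{eq:bounded}
\left|\partial_\vy^\beta\partial_t^lg_i\right|\le C_\beta\qquad\text{for all $\beta$ and $0\le l\le m+1$},
\end{equation}
and
\begin{equation}\label{eq:flag}
\left|\det\left(\partial_t^lg_i\right)_{r\le i,l\le m}\right|\ge C^{-1},\qquad r=1,\ldots,m.
\end{equation}
The function $\Phi$ may depend on $N$, but the constants $C$ and $C_\beta$ may not.

\begin{theorem}\label{thm:phase}
Under these assumptions, for every compact set $\cK\subseteq\cU$ we have
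\begin{align*}
\int_\cK\left|\sum_{N<n\le2N}a_n\e\left(\Phi(\vy,n/N)\right)\right|^{m(m+1)}&d\vy\\
\le N^{o(1)}&\prod_{i=1}^m\left(1+\frac{N^i}{L_i}\right)\|\va\|^{m(m+1)}.
\end{align*}
\end{theorem}

If $\cK$ has an interior point $\vy_0$ and $L_i\le N^i$ for all $i$, then this is sharp for {\it every\/} such $\Phi$. Indeed, with $a_n=\e(-\Phi(\vy_0,n/N))$ the sum is $\gg N$ on a box of volume $\gg(L_1\cdots L_m)^{-1}$. The usual non-degeneracy condition, which is~\eqref{eq:flag} with $r=1$, is not enough. It holds for $\Phi=Ny_1t^2+N^2y_2t$, for which the unweighted sixth moment over $[0,1]^2$ is $\gg N^4$.

\subsection{Subspaces and Diophantine inequalities}
We obtain~\eqref{eq:Wooley} for real polynomials, and for systems of real powers.

\begin{cor}\label{cor:real}
Suppose that either
\begin{itemize}
\item[(i)] $\varphi_1,\ldots,\varphi_m\in\R[T]$ and $1,\varphi_1,\ldots,\varphi_m$ are linearly independent, or
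\item[(ii)] $\varphi_i(T)=T^{c_i}$ with real $c_1<\ldots<c_m$ such that $c_i\ge i$ for all $i$.
\end{itemize}
Then~\eqref{eq:Wooley} holds. For $s\le s(m)$, the system
$$
\left|\sum_{j=1}^s\left(\varphi_i(n_j)-\varphi_i(n_{s+j})\right)\right|\le1,\qquad i=1,\ldots,m,
$$
has at most $N^{s+o(1)}$ solutions in integers $1\le n_1,\ldots,n_{2s}\le N$.
\end{cor}

\subsection{Moment curves}
For a curve Theorem~\ref{thm:main} gives only the second moment. In the presence of curvature, Theorem~\ref{thm:phase} gives much more.

\begin{theorem}\label{thm:curve}
Let $d\ge2$ and let $\vx(y)$ be smooth on a neighbourhood of a compact interval $\cY$. Suppose that for each $l=1,\ldots,d$ the Wronskian of $x_{d-l+1}',\ldots,x_d'$ has no zero on $\cY$. Then for every positive integer $s$ with
\begin{equation}\label{eq:s-range}
s\le\min_{2\le l\le d}\left(\frac{l(l-1)}2+\frac dl-1\right)
\end{equation}
we have
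$$
\int_\cY|S_{\va,d}(\vx(y);N)|^{2s}dy\le N^{o(1)}\|\va\|^{2s}.
$$
\end{theorem}

The minimum in~\eqref{eq:s-range} is $(3/2+o(1))d^{2/3}$ as $d\to\infty$. The theorem applies to the moment curve $(y,\ldots,y^d)$ on $[\delta,1]$ for any fixed $0<\delta<1$. For this curve~\cite{ChSh} gives square root cancellation only for $s=1$.

\section{Preliminaries}

\subsection{Decoupling}
Let $\gamma(\tau)=(\tau,\ldots,\tau^m)$. We use the decoupling theorem~\cite[Theorem~1.2]{BDG} in its standard formulation for Fourier supports, see~\cite[Theorem~1.2]{GLYZ}. For $m=1$ it follows from orthogonality.

\begin{lemma}\label{lem:dec}
Let $p=m(m+1)$ and let $K$ be a power of $2$. Let $f_1,\ldots,f_K$ be Schwartz functions on $\R^m$ such that $\widehat{f_j}$ is supported within distance $K^{-m}$ of $\gamma([(j-1)/K,j/K])$. Then
$$
\|f_1+\ldots+f_K\|_p\ll K^\eps\left(\|f_1\|_p^2+\ldots+\|f_K\|_p^2\right)^{1/2}.
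$$
\end{lemma}

\subsection{Bounds on exponential integrals}
The next lemma follows from integration by parts and the van der Corput lemma~\cite[Chapter~VIII, Section~1]{Stein}, after a partition of unity on each piece of which a single derivative is large.

\begin{lemma}\label{lem:osc}
Let $Q\ge1$. Let $w$ be smooth and compactly supported in a fixed bounded open interval, with $w^{(j)}\ll_j1$ for $j\ge0$. Let $f$ be a smooth real function on this interval with $f^{(j)}\ll_jQ$ for $j\ge1$ and
$$
\max_{1\le j\le l}|f^{(j)}(y)|\gg Q
$$
at every point. Then $\int w(y)\e(f(y))\,dy\ll Q^{-1/l}$. If $l=1$, the integral is $O(Q^{-B})$.
\end{lemma}

\subsection{Wronskians and local coordinates}

\begin{lemma}\label{lem:Wr}
If $c_1<\ldots<c_m$ are real and $c_i\ge i$, then for $1\le r\le m$ the determinant $\det(\partial_t^l\,t^{c_i})_{r\le i,l\le m}$ has no zero for $t>0$.
\end{lemma}

\begin{proof}
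By the Vandermonde formula it equals
$$
\prod_{i=r}^mt^{c_i-i}c_i(c_i-1)\cdots(c_i-r+1)\prod_{r\le i<j\le m}(c_j-c_i).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:chart}
Near a regular point of type $(k_1,\ldots,k_m)$, the functions $y_i=x_{k_i}$, $i=1,\ldots,m$, are local coordinates on $\cM$. In these coordinates $\partial P_{\vx(\vy)}/\partial y_i$ is a monic polynomial of degree $k_i$.
\end{lemma}

\begin{proof}
The leading coefficient of a non-zero tangent vector is in one of the positions $k_1,\ldots,k_m$. Hence the projection to these coordinates is injective on the tangent space, which gives the first assertion. The vector $\partial\vx/\partial y_i$ has $1$ in position $k_i$ and $0$ in position $k_j$ for $j\ne i$. So its leading coefficient is the one in position $k_i$.
\end{proof}

\section{Proofs of general results}

\subsection{Proof of Theorem~\ref{thm:phase}}
Put $s=s(m)$ and $p=2s$, and normalise $\|\va\|=1$. We cover $\cK$ by finitely many small balls. Thus we may assume that the radius $\eta$ of $\cU$ is sufficiently small in terms of the constants in~\eqref{eq:bounded} and~\eqref{eq:flag}, and we may replace the indicator function of $\cK$ by $w^p$, where $w\ge0$ is a fixed smooth function with compact support in $\cU$.

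For $1\le r\le m+1$ and an interval $\cI\subseteq(N,2N]$, let
$$
F_{r,\cI}(\vz,\vy)=w(\vy)\sum_{n\in\cI}a_n\e\left(z_1n+\ldots+z_{r-1}n^{r-1}+\Phi(\vy,n/N)\right)
$$
and
$$
M_r(\cI)=\left(\int_{[0,1]^{r-1}}\int_\cU|F_{r,\cI}(\vz,\vy)|^p\,d\vy\,d\vz\right)^{1/p}.
$$
We have to estimate $M_1((N,2N])^p$. The relevant scales are
$$
\delta_r=L_r^{-1/(m+1)},\qquad r=1,\ldots,m.
$$
The first lemma lets us shorten the intervals as long as their length is at least $\delta_rN$.

\begin{lemma}\label{lem:step}
Let $1\le r\le m$ and $\delta_r\le\delta\le N^{-\eps}$. Let $K$ be the largest power of $2$ with $K\le\delta^{-1/(2m)}$. Any interval $\cI\subseteq(N,2N]$ of length at most $\delta N$ can be partitioned into intervals $\cI_1,\ldots,\cI_K$ of length at most $\delta N/K$ such that
$$
M_r(\cI)\ll K^\eps\left(\sum_{j=1}^KM_r(\cI_j)^2\right)^{1/2}+N^{-B}.
$$
\end{lemma}

\begin{proof}
Let $Nt_0$ be the left endpoint of $\cI$. We write its points as $n=N(t_0+\delta\tau_n)$ with $\tau_n\in[0,1]$, and define the $\cI_j$ by dividing the range $[0,1]$ of $\tau_n$ into $K$ equal parts. Fix $y_1,\ldots,y_{r-1}$. All estimates below are uniform in these variables.

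{\bf Rescaling.} Put $\lambda=L_r$ and $Z=\lceil\lambda\rceil$. Choose a smooth compactly supported $\psi\ge0$ with $\sum_{j\in\Z}\psi(z+j)^p=1$. For any continuous function $f$ of period $1$,
\begin{equation}\label{eq:unfold}
\int_\R\psi(z/Z)^pf(z)\,dz=Z\int_0^1f(z)\,dz.
\end{equation}
We let $\vz$ range over $\R^{r-1}$ and use the variables
$$
\vX=\left(Nz_1,\ldots,N^{r-1}z_{r-1},L_ry_r,\ldots,L_my_m\right),
$$
which range over a convex open set $\cD\subseteq\R^m$. Define
$$
\Psi(\vX,t)=\sum_{i<r}X_it^i+\Phi(\vy,t),\qquad\chi(\vX)=w(\vy)\prod_{i<r}\psi(z_i/Z).
$$
The derivative $\partial\Psi/\partial X_i$ equals $t^i$ for $i<r$ and $g_i$ for $i\ge r$. As $L_i\ge\lambda$ for $i\ge r$, it follows from~\eqref{eq:bounded} that
\begin{equation}\label{eq:tame}
\partial_\vX^\beta\partial_t^l\Psi\ll_\beta\lambda^{1-|\beta|},\qquad\partial_\vX^\beta\chi\ll_\beta\lambda^{-|\beta|}
\end{equation}
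for $|\beta|\ge1$ and $l\le m+1$.

{\bf Taylor coefficients as coordinates.} Let
$$
u_l=\frac1{l!}\partial_t^l\Psi(\vX,t_0),\qquad l=1,\ldots,m.
$$
The Jacobian matrix $\partial\vu/\partial\vX$ is block triangular. Its first diagonal block is unipotent, and up to the factors $1/l!$ the second is the matrix in~\eqref{eq:flag}. Hence it is bounded and has a bounded inverse. It varies by $O(\eta)$ on the convex set $\cD$, so for small $\eta$ the map $\vX\mapsto\vu$ is a diffeomorphism of $\cD$ onto its image. By~\eqref{eq:tame}, all derivatives of positive order of the map $\vX\mapsto\lambda^{-1}\vu(\lambda\vX)$ are bounded. The same is then true of its inverse, which means that
\begin{equation}\label{eq:inverse}
\partial_\vu^\beta\vX\ll_\beta\lambda^{1-|\beta|},\qquad|\beta|\ge1.
\end{equation}

Put $v_l=\delta^lu_l$. Taylor's formula gives
$$
\Psi(\vX,n/N)=\Psi(\vX,t_0)+\vv\cdot\gamma(\tau_n)+\delta^{m+1}E_n,
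$$
where
$$
E_n=\frac{\tau_n^{m+1}}{m!}\int_0^1(1-\vartheta)^m\,\partial_t^{m+1}\Psi(\vX,t_0+\vartheta\delta\tau_n)\,d\vartheta.
$$
By~\eqref{eq:tame}, \eqref{eq:inverse} and the chain rule, $\partial_\vu^\beta E_n\ll_\beta\lambda^{1-|\beta|}$ for $|\beta|\ge1$. The hypothesis $\delta\ge\delta_r$ says precisely that $\lambda\delta^m\ge\delta^{-1}$. Therefore
$$
\partial_\vv^\beta\left(\delta^{m+1}E_n\right)\ll_\beta\delta\,(\lambda\delta^m)^{1-|\beta|}\le\delta^{|\beta|},\qquad|\beta|\ge1.
$$
Likewise the function $\chi\,|\det(\partial\vX/\partial\vu)|^{1/p}$ is bounded, and its derivatives of order $|\beta|$ in $\vv$ are $O_\beta((\lambda\delta^m)^{-|\beta|})$. So the functions
$$
A_n(\vv)=\chi(\vX)\left|\det\frac{\partial\vX}{\partial\vu}\right|^{1/p}\e\left(\delta^{m+1}E_n\right),
$$
extended by zero, are smooth on $\R^m$, have compact support of measure at most $N^{O(1)}$, and satisfy
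\begin{equation}\label{eq:An}
\partial_\vv^\beta A_n\ll_\beta\delta^{|\beta|}\qquad\text{for all $\beta$}.
\end{equation}
Using~\eqref{eq:unfold} and changing variables, for every interval $\cJ\subseteq\cI$ we obtain
\begin{equation}\label{eq:change}
\begin{split}
\int_{[0,1]^{r-1}}\int|F_{r,\cJ}|^p\,&dy_r\ldots dy_m\,d\vz\\
&=\kappa\int_{\R^m}\left|\sum_{n\in\cJ}a_nA_n(\vv)\e(\vv\cdot\gamma(\tau_n))\right|^pd\vv,
\end{split}
\end{equation}
where $\kappa\le N^{O(1)}$ depends neither on $\cJ$ nor on $y_1,\ldots,y_{r-1}$.

{\bf Decoupling.} By~\eqref{eq:An}, for every positive integer $k$ we have
$$
\widehat{A_n}(\bxi)\ll_kN^{O(1)}(\delta/|\bxi|)^k,
$$
and the exponent $O(1)$ is independent of $k$. Let $\widetilde A_n$ be obtained by multiplying $\widehat{A_n}$ by a smooth cutoff which is supported in $|\bxi|\le\delta^{1/2}$ and equals $1$ for $|\bxi|\le\delta^{1/2}/2$. The Hausdorff--Young inequality gives
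$$
\|A_n-\widetilde A_n\|_p\ll_kN^{O(1)}\delta^{k/2}.
$$
Since $\delta\le N^{-\eps}$, this is smaller than any given power of $N$ once $k$ is large. As $\delta^{1/2}\le K^{-m}$, Lemma~\ref{lem:dec} applies to
$$
f_j(\vv)=\sum_{n\in\cI_j}a_n\widetilde A_n(\vv)\e(\vv\cdot\gamma(\tau_n)).
$$
We then replace $\widetilde A_n$ by $A_n$ on both sides and use~\eqref{eq:change}. This proves the required inequality with $y_1,\ldots,y_{r-1}$ fixed. Taking $L^p$-norms in these variables and applying Minkowski's inequality, as we may since $p\ge2$, completes the proof.
\end{proof}

The second lemma shows that below the scale $\delta_rN$ we gain a periodic variable. Here we use that the summation is over integers.

\begin{lemma}\label{lem:gain}
Let $1\le r\le m$ and let $\cJ\subseteq(N,2N]$ have length at most $\delta_rN$. Then
$$
M_r(\cJ)^p\ll N^\eps\left(1+\frac{N^r}{L_r}\right)M_{r+1}(\cJ)^p+N^{-B}.
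$$
\end{lemma}

\begin{proof}
Consider the non-negative trigonometric polynomial
$$
f(\zeta)=\int_{[0,1]^{r-1}}\int_\cU|F_{r+1,\cJ}((\vz,\zeta),\vy)|^p\,d\vy\,d\vz=\sum_{h\in\Z}b_h\e(h\zeta).
$$
We have $f(0)=M_r(\cJ)^p$ and $|b_h|\le b_0=M_{r+1}(\cJ)^p$. So it is enough to show that
\begin{equation}\label{eq:tail}
\sum_{|h|>H}|b_h|\ll N^{-B},\qquad\text{where } H=N^{r+\eps}/L_r.
\end{equation}

To a tuple of integers $n_1,\ldots,n_{2s}\in\cJ$ we attach the linear functional
$$
\Lambda(g)=\sum_{j=1}^s\left(g(n_j/N)-g(n_{s+j}/N)\right).
$$
Expanding the power and integrating over $\vz$, we see that $b_h$ is a sum over the tuples with
\begin{equation}\label{eq:tuples}
\Lambda(t^l)=0,\quad0\le l<r,\qquad\text{and}\qquad\Lambda(t^r)=hN^{-r}.
\end{equation}
Each such tuple contributes a weight of modulus at most $1$, multiplied by
\begin{equation}\label{eq:osc}
\int_\cU w(\vy)^p\,\e\left(\Lambda(\Phi(\vy,\cdot))\right)d\vy.
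\end{equation}
There are at most $N^{2s}$ tuples in total. Hence~\eqref{eq:tail} follows if we show that~\eqref{eq:osc} is smaller than any given power of $N$ when $|h|>H$.

Let $Nt_0\in\cJ$ and put
$$
\nu_l=\Lambda\left((t-t_0)^l\right),\qquad\omega=\max_{r\le l\le m}|\nu_l|.
$$
By~\eqref{eq:tuples}, $\nu_l=0$ for $l<r$ and $\nu_r=hN^{-r}$. Thus
\begin{equation}\label{eq:omega}
\omega\ge N^\eps/L_r=N^\eps\delta_r^{m+1}.
\end{equation}
Taylor's formula and~\eqref{eq:bounded} give
\begin{equation}\label{eq:Taylor}
\partial_\vy^\beta\Lambda(g_i(\vy,\cdot))=\sum_{l=r}^m\frac{\nu_l}{l!}\,\partial_\vy^\beta\partial_t^lg_i(\vy,t_0)+O_\beta\left(\delta_r^{m+1}\right)\ll_\beta\omega.
\end{equation}
Take $\beta=0$ and let $\vy$ be the centre of $\cU$. The matrix in~\eqref{eq:flag} has a bounded inverse, and the error term in~\eqref{eq:Taylor} is $o(\omega)$ by~\eqref{eq:omega}. Hence there is an index $i\ge r$ with
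$$
|\Lambda(g_i(\vy,\cdot))|\gg\omega.
$$
For small $\eta$ this inequality holds on the whole of $\cU$, by~\eqref{eq:Taylor} with $|\beta|=1$.

Consequently the derivative with respect to $y_i$ of the phase in~\eqref{eq:osc} has modulus $\gg Q$, where $Q=L_i\omega$, and all its further derivatives are $O(Q)$. By~\eqref{eq:omega} we have $Q\ge N^\eps$. Lemma~\ref{lem:osc} with $l=1$, applied in the variable $y_i$, gives the required bound.
\end{proof}

We now finish the proof of Theorem~\ref{thm:phase}. Let $1\le r\le m$ and let $\cI\subseteq(N,2N]$ be any interval. We first split $\cI$ into $O(N^\eps)$ intervals of length at most $N^{1-\eps}$ and use the triangle and Cauchy--Schwarz inequalities. Starting from $\delta=N^{-\eps}$, we then apply Lemma~\ref{lem:step} repeatedly, replacing $\delta$ by $\delta/K$ each time, until $\delta<\delta_r$.

We have $\delta/K\le\delta^{1+1/(3m)}$ and $\delta_r\ge N^{-C}$, so the number of steps is bounded in terms of $m$, $C$ and $\eps$. The product of the values of $K$ which occur is at most $\delta_r^{-2}\le N^C$. Finally we apply Lemma~\ref{lem:gain} to each of the resulting intervals $\cJ$. Since $\eps$ and $B$ are arbitrary, this yields a partition of $\cI$ with
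$$
M_r(\cI)^2\ll N^\eps\left(1+\frac{N^r}{L_r}\right)^{2/p}\sum_\cJ M_{r+1}(\cJ)^2+N^{-B}.
$$
Intervals which contain no integer are discarded, so there are never more than $N$ of them. Using this inequality for $r=1,\ldots,m$ in turn, we obtain a partition of $(N,2N]$ such that
$$
M_1((N,2N])^2\ll N^\eps\prod_{r=1}^m\left(1+\frac{N^r}{L_r}\right)^{2/p}\sum_\cJ M_{m+1}(\cJ)^2+N^{-B}.
$$
For each fixed $\vy$ we apply~\eqref{eq:MVT} in degree $m$ to the weights $a_n\e(\Phi(\vy,n/N))$, $n\in\cJ$. This gives
$$
M_{m+1}(\cJ)^2\le N^{o(1)}\sum_{n\in\cJ}|a_n|^2.
$$
Summing over $\cJ$, we conclude the proof.

\subsection{Proof of Theorem~\ref{thm:main}}
By compactness we may assume that $\cK$ lies in one of the charts of Lemma~\ref{lem:chart}. We may also take its domain $\cU$ to be a ball on which all derivatives of $\vx(\vy)$ are bounded. Then $d\mu\ll d\vy$.

We split the sum into $O(\log N)$ dyadic ranges. Ranges of bounded length are estimated trivially, so it suffices to treat a sum over $N<n\le2N$ with $N$ large. Take
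$$
\Phi(\vy,t)=P_{\vx(\vy)}(Nt),\qquad L_i=N^{k_i}.
$$
By Lemma~\ref{lem:chart},
$$
g_i(\vy,t)=t^{k_i}+\sum_{j<k_i}N^{j-k_i}\frac{\partial x_j}{\partial y_i}(\vy)\,t^j.
$$
The sum on the right and all its derivatives are $O(1/N)$. Hence~\eqref{eq:bounded} holds. As $k_i\ge i$, Lemma~\ref{lem:Wr} gives~\eqref{eq:flag} for large $N$. Since $L_i\ge N^i$, the result follows from Theorem~\ref{thm:phase}.

\subsection{Proof of Corollary~\ref{cor:HD}}
Denote the claimed bound by $u(m)$. Then $u(0)=0$ and
$$
u(m)-u(m-1)=1-m(2\alpha-1)/d\ge0.
$$
The set $\cV$ is the union of a smooth semialgebraic manifold $\cM$ of dimension $m$ and a semialgebraic set of smaller dimension. The set $\cM\setminus\cM^*$ is also semialgebraic of smaller dimension. By induction on $m$ and countable stability, it is enough to bound $\dim(\cE_{\va,d,\alpha}\cap\cK)$ for compact $\cK\subseteq\cM^*$. Let $\cK'\subseteq\cM^*$ be a compact neighbourhood of $\cK$, and put $p=m(m+1)$.

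For $X=2^i$ let
$$
S^*(\vx)=\max_{N\le X}|S_{\va,d}(\vx;N)|.
$$
Each range $1\le n\le N$ is a disjoint union of at most $i+1$ dyadic intervals. We apply H\"older's inequality, and then Theorem~\ref{thm:main} to the restriction of $\va$ to each dyadic interval. This gives
$$
\int_{\cK'}S^*(\vx)^p\,d\mu(\vx)\le X^{p/2+o(1)}.
$$
By partial summation, $S^*(\vx)\ll S^*(\vx')$ whenever $|\vx-\vx'|\le X^{-d}$. Hence an $X^{-d}$-separated subset of
$$
\mathcal B_i=\left\{\vx\in\cK:~S^*(\vx)\ge(X/2)^\alpha\right\}
$$
has at most $X^{dm-p(\alpha-1/2)+o(1)}=X^{du(m)+o(1)}$ elements. So $\mathcal B_i$ is covered by this many balls of radius $X^{-d}$. Every point of $\cE_{\va,d,\alpha}\cap\cK$ lies in infinitely many of the sets $\mathcal B_i$, and the result follows.

\section{Proofs of results for special sets}

We use the following standard majorant. The function $\max\{0,1-2|y|\}$ has a non-negative Fourier transform which is $\gg1$ on $[-1,1]$. Hence, for any real functions $\varphi_1,\ldots,\varphi_m$, the number of solutions of the system in Corollary~\ref{cor:real}, counted with the weights $|a_{n_1}\cdots a_{n_{2s}}|$, is
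\begin{equation}\label{eq:majorant}
\ll\int_{[-1,1]^m}\left|\sum_n|a_n|\e\left(y_1\varphi_1(n)+\ldots+y_m\varphi_m(n)\right)\right|^{2s}d\vy.
\end{equation}

\subsection{Proof of Corollary~\ref{cor:real}}
In case~(i) the constant terms do not affect the modulus of the sum. Once they are removed, the polynomials span an $m$-dimensional subspace, all of whose points are regular, and Theorem~\ref{thm:main} applies.

In case~(ii) we split the sum dyadically and use Theorem~\ref{thm:phase} with
$$
\Phi(\vy,t)=\sum_{i=1}^my_i(Nt)^{c_i},\qquad L_i=N^{c_i},\qquad g_i=t^{c_i}.
$$
Condition~\eqref{eq:flag} is Lemma~\ref{lem:Wr}.

In both cases we get~\eqref{eq:Wooley} with any fixed compact domain of integration. The bound on the number of solutions then follows from~\eqref{eq:majorant} and H\"older's inequality.

\subsection{Proof of Theorem~\ref{thm:curve}}
As before, we may assume that the sum is over $N<n\le2N$ and that $\|\va\|=1$. For a tuple $n_1,\ldots,n_{2s}$ put
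$$
\xi_k=\sum_{j=1}^s\left(n_j^k-n_{s+j}^k\right),\qquad|\bxi|=\max_{1\le k\le d}|\xi_k|.
$$
Let $R(H)$ be the sum of $|a_{n_1}\cdots a_{n_{2s}}|$ over the tuples with $|\bxi|\le H$.

Suppose that $1\le m\le d$ and $1\le H\le N^{d-m+1}$. We keep only the conditions on $\xi_{d-m+1},\ldots,\xi_d$ and use~\eqref{eq:majorant} with $\varphi_i(T)=T^{d-m+i}/H$. By Lemma~\ref{lem:Wr}, Theorem~\ref{thm:phase} applies with $L_i=N^{d-m+i}/H$. We pass from the moment of order $2s(m)$ to that of order $2s$ by H\"older's inequality if $s\le s(m)$, and by the trivial bound $N^{1/2}$ for the sum otherwise. Thus
\begin{equation}\label{eq:RH}
R(H)\le N^{o(1)}\left(1+\frac H{N^{d-m}}\right)^m\max\left\{1,N^{s-s(m)}\right\}.
\end{equation}

Choose a smooth $w\ge0$ which equals $1$ on $\cY$ and is supported in a slightly larger interval on which the Wronskians are bounded away from zero. After expanding the power, each tuple gives rise to the integral
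$$
J(\bxi)=\int w(y)\e\left(\bxi\cdot\vx(y)\right)dy.
$$
Let $H_l=N^{d-l+\eps}$, where $0<\eps<1$. If $|\bxi|>H_l$, then $\xi_k\ll N^{d-l}=o(|\bxi|)$ for all $k\le d-l$. The condition on the Wronskian of $x'_{d-l+1},\ldots,x'_d$ then implies that at each point one of the first $l$ derivatives of $\bxi\cdot\vx(y)$ has modulus $\gg|\bxi|$. By Lemma~\ref{lem:osc} we get $J(\bxi)\ll H_l^{-1/l}$, and $J(\bxi)\ll N^{-B}$ if $l=1$.

So the tuples with $|\bxi|>H_1$ are negligible. For $2\le l\le d$ we use~\eqref{eq:RH} with $m=l-1$. The tuples with $H_l<|\bxi|\le H_{l-1}$ contribute
$$
\ll H_l^{-1/l}R(H_{l-1})\ll N^{1-d/l+O(\eps)}\max\left\{1,N^{s-l(l-1)/2}\right\}\ll N^{O(\eps)},
$$
by~\eqref{eq:s-range}. Finally, \eqref{eq:s-range} implies $s\le s(d)$. Hence~\eqref{eq:RH} with $m=d$ shows that the tuples with $|\bxi|\le H_d=N^\eps$ contribute $O(N^{O(\eps)})$. This completes the proof.

\section{Comments}

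Theorem~\ref{thm:main} does not prove the conjecture of Demeter and Langowski~\cite{DL} as they state it, since their integral also covers the irregular points. Example~\ref{ex:irreg} shows that such points cannot be included in general. It would be interesting to find geometric conditions, in arbitrary codimension, under which they can.

Near a regular point of type $(k_1,\ldots,k_m)$, Remark~\ref{rem:sharp} suggests that the true critical exponent is $2(k_1+\ldots+k_m)$. We do not reach it unless $k_m=m$. Already for the line $x_1=\ldots=x_{d-1}=0$ it would give square root cancellation in the moment of order $2d$ of $\sum_{n\le N}\e(xn^d)$, which is Hypothesis~K$^*$ and is open for every $d\ge3$. Theorem~\ref{thm:curve} suggests that curved manifolds are easier in this respect, and we do not expect the range~\eqref{eq:s-range} to be optimal.

\end{document}
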